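# Rationality of nodal del Pezzo fibrations and Fano threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which del Pezzo fibrations of degree at most 3 over $\mathbb P^1$, and which Fano threefolds of Picard rank one, are rational, when the total space is $\mathbb Q$-factorial with at worst nodes. Together with the criterion for conic bundles, this solves the rationality problem for smooth and nodal three-dimensional Mori fibre spaces. We deduce that rationality is deformation invariant for these threefolds.

## 1. Results

We work over $\mathbb C$. *Nodal* means having at worst ordinary double points, so it includes smooth. A *nodal Mori fibre space* is a contraction $X\to B$ of a projective $\mathbb Q$-factorial nodal threefold, with $\dim B<3$, $\rho(X/B)=1$ and $-K_X$ relatively ample.

### Previous results

- **Conic bundles.** Cavenaghi, Katzarkov, Pomerleano and Zhang [CKPZ] recently proved Shokurov's rationality criterion. It also covers del Pezzo fibrations of degree 4, which are birational to conic bundles. Fibrations of degree at least 5 over $\mathbb P^1$ are rational.
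- **Del Pezzo fibrations of degree at most 3.** Pukhlikov [Pu] proved birational rigidity for sufficiently twisted smooth fibrations. Grinenko [Gr] went further for smooth fibrations of degrees 1 and 2, and [KOPP] treats certain singular ones of degree 1. For smooth cubic fibrations, Cheltsov [Ch] decided rationality of the *general* member of each family. Krylov and Okada [KO] treated stable rationality of *very general* members.
- **Fano threefolds.** Irrationality is known for factorial nodal quartics [Me], sextic double solids [CP] and quartic double solids [CKPZ]. Prokhorov [P2, P3] restricted the possible irrational singular cases. Quantum cohomology has been applied to smooth cubic, quartic and ordinary Gushel–Mukai threefolds [Cai, QC].

### New results

**Theorem A.** *Let $X\to\mathbb P^1$ be a nodal Mori fibre space whose fibres have degree $d\le3$. Then $X$ is rational if and only if $d=3$ and $X$ is either*

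1. *a divisor of bidegree $(1,3)$ in $\mathbb P^1\times\mathbb P^3$, or*
2. *the blow-up of a singular cubic threefold along a plane cubic curve in its smooth locus.*

**Theorem B.** *A $\mathbb Q$-factorial nodal Fano threefold of Picard rank one is irrational if and only if it has index 1 and genus at most 6, or has index 2 and degree at most 2, or is a smooth cubic, or is smooth of index 1 and genus 8.*

**Theorem C.** *Consider a smooth projective family of threefolds over an irreducible variety. If the very general fibre is birational to a nodal Mori fibre space, then either all fibres are rational or none is.*

There is no generality assumption in Theorems A and B, and no bound on the number of nodes. To my knowledge, Theorem A is new even for smooth cubic fibrations. The main new cases of Theorem B are arbitrary factorial nodal double Veronese cones and intersections of a quadric and a cubic. Mori fibre spaces with worse singularities are not treated.

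### Method

Our use of smoothings and of the two-ray game is in the spirit of Kaloghiros [Ka]. She studies a singular threefold by computing on a smoothing and specialising the result, and she resolves a finite list of numerical possibilities by the two-ray game.

She specialises Sarkisov links, and obtains rationality. We specialise a summand of the quantum connection, an "atom" in the sense of [KKPY], and obtain irrationality. Each node enlarges the summand by at most one vector (§5), and the associativity equations show that the obstruction survives (§4). This handles all del Pezzo fibrations with $(-K_X)^3\le 2d$. The two-ray game, and in one case a deformation of the link, reduces the others to Fano threefolds and conic bundles (§7).

## 2. The obstruction

Let $\mathcal O$ be a field containing $\mathbb C$, or a formal power series ring over one. A *quantum module* is a free $\mathcal O[[z]]$-module $L$ of finite rank, with a flat connection and a flat perfect pairing that is hermitian for $z\mapsto -z$. Put $\theta=\nabla_{z\partial_z}$. We require $z\theta$ and $z\nabla_v$ to preserve $L$, for vector fields $v$ on the base. If there is a distinguished variable $Q$, we use vector fields logarithmic along $Q=0$.

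On $L/zL$, the operators $U=-z\theta$ and $C_v=z\nabla_v$ commute and are self-adjoint. If the residue field is algebraically closed, $L$ splits canonically into orthogonal *blocks*, indexed by the eigenvalues $u$ of $U$ at the closed point [HYZZ].

For a smooth projective variety $Y$, the big quantum product on $H^{\rm ev}(Y)$ defines a quantum module with
$$\theta=z\partial_z-z^{-1}U+\mu .$$
Here $U$ is multiplication by the Euler field, and $\mu=k-\frac12\dim Y$ on $H^{2k}$. The *blocks of $Y$* are the blocks over an algebraic closure of the fraction field of the coefficient ring. Polynomial relations among the entries of $U$ can be checked coefficientwise, so the choice of completion of that ring is immaterial.

Let $R_\alpha$ be the rank two module with
$$\theta b_0=\alpha b_0-z^{-1}b_1,\qquad \theta b_1=-\alpha b_1.$$
The residue of $\theta$ on $R_\alpha+\theta R_\alpha$ has eigenvalues $\alpha$ and $-\alpha-1$. So $R_\alpha\cong R_{-1/2}$ only if $\alpha=-\frac12$.

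Call a smooth projective threefold *obstructed* if it has a block of rank at least 3, or a block on which $\theta+u/z$ is isomorphic to $R_\alpha$ with $\alpha\ne-\frac12$. The next statement is a form of the criteria in [KKPY, Cai, QC].

**Proposition 2.1.** *Being obstructed is invariant under birational equivalence and smooth projective deformation. An obstructed threefold is irrational.*

*Proof.* Genus zero Gromov–Witten invariants are deformation invariant.

Iritani [Ir, Theorem 1.1] considers the blow-up of $Y$ along a smooth centre $Z$ of codimension $r$. After extending scalars and making an invertible change of variables, its quantum module is the direct sum of that of $Y$ and $r-1$ copies of that of $Z$. The unit coordinates of the summands are independent variables, so the summands have disjoint spectra.

The blocks of a point or of $\mathbb P^1$ have rank one. A curve of positive genus has one block, of rank two, which has scalar $U$ or is of type $R_{-1/2}$. Weak factorisation now gives birational invariance. Finally, the blocks of $\mathbb P^3$ have rank one. ∎

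We call a singular threefold obstructed if its resolutions are. We shall use the following result.

**Theorem 2.2** ([CKPZ, Theorem 3.1 and Proposition 4.2]). *A standard conic bundle over a rational surface $S$, with discriminant $\Delta$ and $|2K_S+\Delta|\neq\emptyset$, has a smooth model with a block of rank at least 3.*

## 3. Normal forms and potentials

A basis of a quantum module over $\mathbb C$ is *normal* if the pairing is a constant matrix $\eta$, and $\theta=z\partial_z-U/z+\mu$ with $U$ constant and $\mu$ diagonal. If there is a variable $Q$, we also require the residue along $Q=0$ to be $F/z$ with $F$ constant and nilpotent.

We need three types of block. In the table, $c\ne0$.

| Type | Normal basis | Diagonal of $\mu$ | $(U-u)v_t$ |
|---|---|---|---|
| $\mathrm{II}_\alpha$ | $v_t,v_p$ | $\alpha,\ -\alpha$ | $cv_p$ |
| $\mathrm{III}_\gamma$ | $v_t,v_s,v_p$ | $\gamma-1,\ 0,\ 1-\gamma$ | $v_s+c'v_p$ |
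| $\mathrm{IV}_{\nu,\kappa}$ | $v_t,v_y,v_s,v_p$ | $-\nu-\frac12,\ \nu-\frac12,\ \frac12-\nu,\ \nu+\frac12$ | $cv_y+\kappa v_s+c'v_p$ |

The nonzero pairings are $\eta_{tp}=1$, together with $\eta_{ss}=1$ in type III and $\eta_{ys}=1$ in type IV. We require $U$ to be a multiplication operator in the algebra with unit $v_t$ and
$$v_a\circ v_b=\eta_{ab}v_p\qquad(a,b\ne t).\tag{1}$$
In type IV, $F$ is multiplication by $v_s$. We always assume $0\le\gamma<\frac12$ and $\frac12<\nu<1$.

Say that $L$ is *Fuchsian with exponents $\lambda_0,\dots,\lambda_{r-1}$* if it has rank $r$ and is generated under $z\theta$ by a vector killed by a monic operator in $\mathbb C[[z]][\theta]$ congruent to $\prod(\theta-\lambda_j)$ modulo $z$.

**Lemma 3.1.** *Let $L$ be a block over $\mathbb C$ with $u=0$.*

1. *If $L$ is Fuchsian with exponents $\alpha,-\alpha-1$, where $\alpha\in\{0,\pm\frac16\}$, it has type $\mathrm{II}_\alpha$.*
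2. *If $L$ is Fuchsian with exponents $\gamma-1,-1,-\gamma-1$, it has type $\mathrm{III}_\gamma$.*
3. *Suppose $L$ is free over $\mathbb C[[z]][F]/(F^2)$, with $F$ self-adjoint, $\theta F=F(\theta+1)$ and $(U-\kappa F)^2=0$. If $L/FL$ is Fuchsian with exponents $-\nu-\frac12,\ \nu-\frac32$, then $L$ has type $\mathrm{IV}_{\nu,\kappa}$.*

*Proof.* In each list, no exponent exceeds an earlier one by a positive integer. The Frobenius method therefore factors the operator into first order factors. This gives a basis $b_j$ in which $\theta$ is triangular, with diagonal entries $\mu_j+O(z)$, where $\mu_j=\lambda_j+j$, and with entries $-z^{-1}$ next to the diagonal. In case 3, lift this basis and add $b_2=Fb_0$ and $b_3=Fb_1$.

Rescaling makes the diagonal constant. For $i<j$ and $k\ge0$, adding $az^kb_j$ to $b_i$ changes the $(i,j)$ entry by $a(k+\mu_j-\mu_i)z^k$. It otherwise changes only entries farther from the diagonal. So all regular off-diagonal terms can be removed, except for one constant term when $\alpha=0$.

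In that case $\theta b_0=-b_1/z+ab_1$ and $\theta b_1=0$. Flatness of the pairing shows successively that $(b_1,b_1)=0$, that $(b_0,b_1)$ is a nonzero constant, that $a=0$, and that $(b_0,b_0)$ is constant. Adding a multiple of $b_1$ makes $b_0$ isotropic.

In the other cases, $G_{ij}=(b_i,b_j)$ satisfies
$$zG_{ij}'=(\mu_i+\mu_j)G_{ij}+z^{-1}\big[(Ub_i,b_j)-(b_i,Ub_j)\big].$$
If the entries with larger indices are constant, the bracket vanishes and $G_{ij}$ is a multiple of $z^{\mu_i+\mu_j}$. By descending induction, it suffices to check the entries for which $\mu_i+\mu_j$ is a positive integer. In case 3 this is $G_{23}$, which vanishes because $F^2=0$. For $\gamma=0$ these are $G_{22}$ and $G_{12}$. They vanish, since otherwise $G_{12}$, respectively $G_{02}$, would contain a logarithm. This proves 1 and 2, after scaling.

In case 3, the same induction applied to $\theta F=F(\theta+1)$ shows that we still have $Fb_0=b_2$ and $Fb_1=b_3$. For $N=U-\kappa F$, write
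$$Nb_0=cb_1+c_1b_2+c'b_3,\qquad Nb_1=c_2b_2+c_3b_3.$$
Then $N^2=0$ gives $c_2=0$ and $c_3=-c_1$. Self-adjointness gives $c_3=c_1$. Hence $c_1=c_2=c_3=0$. ∎

We recall the standard construction of a Frobenius potential; compare [Du, HYZZ].

**Lemma 3.2.** *Let $L$ be a quantum module over a power series ring over $\mathbb C$. Suppose its closed fibre has a normal basis $(v_a)$ such that $v\mapsto C_vv_t$ is surjective. In the logarithmic case, suppose $Fv_t=v_s$.*

*Then the basis extends canonically so that $\eta$ and $\mu$ are constant and*
$$\nabla=d+z^{-1}\sum C_a\,dt^a,\qquad \theta=z\partial_z-z^{-1}C_{\mathcal E}+\mu,\qquad C_av_t=v_a .$$
*The $t^a$ are part of a coordinate system. In the logarithmic case $t^s=\log Q$, after multiplying $Q$ by a unit. There is a potential $\Phi$ in the $t^a$ with $\eta(C_av_b,v_c)=\Phi_{abc}$. With $d_a=1-\mu_a+\mu_t$ and suitable constants $r^a$,*
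$$\mathcal E=\sum(d_at^a+r^a)\partial_a,\qquad \mathcal E\Phi_{abc}=(3+2\mu_t-d_a-d_b-d_c)\Phi_{abc}.$$

*Proof.* Solving order by order gives a unique gauge transformation $S$, Laurent in $z$ and equal to 1 at the closed point, that turns the connection along the base into $d+z^{-1}F\,dQ/Q$. This uses the invertibility of $k+z^{-1}\operatorname{ad}F$ for $k\geq1$. By flatness, $\theta$ and the pairing then take their closed-point form.

Factor $S=S_+S_-$, with $S_+$ regular in $z$ and $S_-=1+O(z^{-1})$. Comparing orders at $z=0$ and $z=\infty$ shows that, in the basis $S_+$, the connection is $d+C/z$ and $z\partial_z-U/z+\mu$, with constant pairing.

Flatness says that $dC=0$, that the $C_v$ and $U$ commute, and that $dU=C-[\mu,C]$. Define the $t^a$ by $Cv_t=\sum v_a\,dt^a$. Since $v_t$ is cyclic, $C=\sum C_a\,dt^a$ and $U=C_{\mathcal E}$ for some $\mathcal E$. Closedness and self-adjointness give $\Phi$. The equation for $dU$ gives the last two formulas. ∎

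## 4. The obstruction survives

Consider a module as in Lemma 3.2 with two further properties.

- Its closed fibre is the orthogonal sum of a block of type II, III or IV and $n\ge0$ lines $\mathbb Ce_i$, on which $U=u$, $\mu=0$ and $\eta(e_i,e_i)=1$.
- For each $i$, the module has an involution, covering an involution of the base, that changes the sign of $e_i$ and fixes the other basis vectors at the closed point.

Call the flat coordinates $t,p$, then $s,y$ where present, and $x_1,\dots,x_n$. Let $w$ denote the coordinates other than $t$ and $p$. Then
$$\Phi=\tfrac12t^2p+\tfrac12t\,\eta(w,w)+f(p,w),$$
and $f$ is even in each $x_i$. We ignore polynomials of degree at most two in $f$. In type IV, $s=\log Q$ and $f$ is a power series in $Q$.

By parity, the operators $C_a$ of the original block act on each $e_i$ by scalars along $x=0$. The nilpotent ones therefore kill $e_i$. This has two consequences. First, (1) holds for the whole basis at the closed point, so all third derivatives of $f$ vanish there. Second,
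$$f|_{x=0}=0\quad\Longrightarrow\quad f=O(|x|^4).\tag{2}$$

After translating $t,p,y$, the Euler field and the weight of $f$ are as follows.

| Type | $\mathcal E-t\partial_t$ | Weight |
|---|---|---|
| II | $(1+2\alpha)p\partial_p+(1+\alpha)\sum x_i\partial_i$ | $3+2\alpha$ |
| III | $(2\gamma-1)p\partial_p+(1+\gamma s)\partial_s+\gamma\sum x_i\partial_i$ | $1+2\gamma$ |
| IV | $-2\nu p\partial_p+(1-2\nu)y\partial_y+\kappa\partial_s+(\frac12-\nu)\sum x_i\partial_i$ | $2-2\nu$ |

At the closed point, $p\ne0$ in type II, $s=0$ in type III, and $y\neq0$ in type IV.

**Proposition 4.1.** *In type $\mathrm{II}_\alpha$ with $n=0$, the generic fibre is an exponential twist of $R_\alpha$. The generic algebra has a local factor of dimension at least 3 in each of these cases:*

- *type $\mathrm{II}_\alpha$ with $\alpha\ge0$ and $n\ge1$;*
- *type $\mathrm{III}_\gamma$;*
- *type $\mathrm{IV}_{\nu,\kappa}$ with $\kappa\le0$.*

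Such a factor gives a block of rank at least 3.

Subscripts will denote derivatives, and the indices $i,j,m$ refer to the variables $x$. "Order" and "degree" refer to $x$ unless stated otherwise. Put $\langle g,h\rangle=\sum\eta^{ab}g_ah_b$, summed over the coordinates $w$. Associativity says that
$$[ab|cd]:=\eta_{ab}f_{pcd}+\eta_{cd}f_{pab}+\langle f_{ab},f_{cd}\rangle$$
is symmetric in $a,b,c,d\neq t$.

**Lemma 4.2.** *Let $P,R$ be polynomials in $x$ over a domain of characteristic zero, even in each variable. If $P\neq0$ is divisible by $\prod x_i^2$ and $R$ is nonconstant, then $\operatorname{Hess}(R)\operatorname{grad}P\ne0$.*

*Proof.* Let $x^{2J}$ be the lexicographically largest monomial of $P$. Write $R=\sum r_Kx^{2K}$, and let $1_m$ be the $m$th unit vector. Let $M$ be the largest of the vectors $K-1_m$ with $r_K\ne0$ and $K_m>0$. The numbers $c_m=J_m(M_m+1)r_{M+1_m}$ are not all zero.

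Up to a common nonzero factor, the coefficient of $x^{2J+2M}$ in $x_i\sum_mR_{im}P_m$ is $c_i+2M_i\sum_m c_m$. If these all vanished, summing over $i$ would give $\sum c_m=0$. Then every $c_i$ would be zero. ∎

### Proof in type II

At $x=0$, the function $f_{ppp}$ is a multiple of a power of $p$ and vanishes at the closed point. So it is zero. This settles $n=0$.

For $n\geq1$, (2) and homogeneity give
$$f=\sum_{k\ge4}p^{m_k}P^{(k)}(x),\qquad m_k=-1-\frac{(k-4)(1+\alpha)}{1+2\alpha}<0,$$
where $P^{(k)}$ is a form of degree $k$. We use the equations
$$f_{ppp}=\langle f_{ip},f_{ip}\rangle-\langle f_{ii},f_{pp}\rangle,\tag{3}$$
$$f_{pii}+f_{pjj}=\langle f_{ij},f_{ij}\rangle-\langle f_{ii},f_{jj}\rangle\qquad(i\ne j).\tag{4}$$

If $f$ has order $k>4$, the left side of (3) has order $k$, because $m_k<0$. The right side has order at least $2k-4>k$. Hence $P^{(4)}=0$ implies $f=0$.

Write $P^{(4)}=\sum a_ix_i^4/24+\sum_{i<j}b_{ij}x_i^2x_j^2/4$, and put $b=b_{ij}$. The coefficients of $x_i^4$ and $x_j^4$ in (3), and of $x_i^2$ in (4), give
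$$a_i(a_i-3)=0,\qquad 3b^2-4a_jb+3a_j=0,\qquad a_i+b=2a_ib-2b^2.$$
So either all $a_i$ and $b_{ij}$ vanish, or all $a_i=3$ and all $b_{ij}=1$. In the second case $P^{(4)}=(\sum x_i^2)^2/8$.

In that case apply Dubrovin's inversion [Du, Appendix B]. It preserves the associativity equations and the multiplication of vector fields, and here it reads
$$\hat x=x/p,\qquad \hat p=-1/p,\qquad \hat f=p^{-2}\big(f-P^{(4)}/p\big).$$
The function $\hat f$ has no quartic term. In its term of degree $k$, the exponent of $\hat p$ is
$$2-k-m_k=-1-\frac{(k-4)\alpha}{1+2\alpha}<0.$$
So $\hat f=0$ by the argument above. In both cases the generic algebra is (1), which is local of dimension $n+2$. ∎

For $\alpha=-\frac16$ the last exponent vanishes at $k=8$, and the proof fails. It has to fail, since singular nodal cubics are rational.

### Proof in type III

We show $f_s=f_p=0$ by induction on $n$. This gives $v_s^2=v_p\ne0$ and $v_s^3=0$, which proves the claim.

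Let $n=0$. Then $v_t$ is cyclic for $U$, so $C_a$ is the unique polynomial in $U$ with $C_av_t=v_a$. The equations $\partial_aU=C_a-[\mu,C_a]$ therefore determine $U$ from its initial value. The potential with $f=0$ gives a solution with the same initial value. Hence $f=0$.

Let $n\ge1$. By induction, $f_s$ and $f_p$ vanish on each hyperplane $x_i=0$, so they are divisible by $\prod x_i^2$. Suppose they are not both zero. Let $l$ be the smaller of their orders, and $k$ the order of $f$. By (2), $4\le k\le l$. We use
$$f_{pij}+\delta_{ij}f_{pss}=\langle f_{si},f_{sj}\rangle-\langle f_{ss},f_{ij}\rangle,\tag{5}$$
$$f_{ppi}=\langle f_{si},f_{sp}\rangle-\langle f_{ss},f_{ip}\rangle,\tag{6}$$
$$\delta_{ij}f_{pps}+\langle f_{ij},f_{sp}\rangle=\langle f_{is},f_{jp}\rangle.\tag{7}$$

By (5), $f_p$ has order at least $k+l-2>l$. Let $h$ be its part of degree $k+l-2$. By (6), $f_{pp}$ has order at least $k+2l-4$. So the first term of (7) does not contribute in degree $2k+l-6$.

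The degree $l$ part of $f$ is independent of $p$. By homogeneity it equals $g(s)P(x)$, where
$$(1+\gamma s)g'=\omega g,\qquad \omega=1-(l-2)\gamma .$$
Here $\omega\neq0$ by the choice of $l$, and $P$ is divisible by $\prod x_i^2$. We now take degree $k+l-4$ in (5) and degree $2k+l-6$ in (7), multiply by $x_j$, and sum over $j$.

*Case $k<l$.* The degree $k$ part of $f$ is a form $R(x)$. Its weight gives $(k-2)\gamma=1$. Hence $\omega<0$, and $g''$ and $g'''$ are nonzero. Equation (5) gives
$$(k+l-3)\operatorname{grad}h=-(k-2)\,g''\operatorname{Hess}(R)\operatorname{grad}P .$$
By Lemma 4.2, $h=g''H(x)$ with $H\ne0$. Also $H$ is divisible by $\prod x_i^2$. Equation (7) gives $g'''\operatorname{Hess}(R)\operatorname{grad}H=0$, contradicting Lemma 4.2.

*Case $k=l$.* Equation (5) gives $(2k-3)\operatorname{grad}h=\chi\operatorname{Hess}(P)\operatorname{grad}P$, where
$$\chi=(k-1)g'^2-(k-2)gg''=\frac{\omega g^2}{(1+\gamma s)^2}\neq0 .$$
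So $h=\chi H(x)$, with $H\neq0$ divisible by $\prod x_i^2$. Equation (7) gives
$$\big[(k-2)g\chi'-(2k-3)g'\chi\big]\operatorname{Hess}(P)\operatorname{grad}H=0 .$$
The bracket equals $-(1+(k-2)\gamma)\,g\chi/(1+\gamma s)$, which is nonzero. This again contradicts Lemma 4.2. ∎

### Proof in type IV

Write $f=\sum_{k\geq0} Q^kf^{(k)}$. At $Q=0$, the equation $[ys|ab]=[ya|sb]$ gives $f^{(0)}_{pab}=0$ for $b\ne y$. So $f^{(0)}_{pyy}$ depends only on $y$. It is homogeneous and vanishes at the closed point, so it is zero. The same argument now applies to $f^{(0)}_{yyy}$ at $x=0$. Thus $f^{(0)}$ is independent of $p$ and vanishes at $x=0$.

We show $f=f^{(0)}$ by induction on $n$. This gives $v_s^2=0$, $v_yv_s=v_p$ and $v_yv_p=0$. In a local factor where $v_p\ne0$, the maximal ideal then has nonzero square, which proves the claim.

**The case $n=0$.** Here $f^{(0)}=0$, and associativity gives
$$\begin{aligned}2f_{pys}&=f_{yyy}f_{sss}-f_{yys}f_{yss},\\ f_{pps}&=f_{pyy}f_{sss}-f_{yys}f_{pss},\\ f_{ppy}&=f_{pss}f_{yyy}-f_{yss}f_{pyy}.\end{aligned}\tag{8}$$
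By the second equation and induction on $k$, each $f^{(k)}$ is a polynomial in $p$. Put $n_k=1+\deg_pf^{(k)}$ when $f^{(k)}\neq0$. The same equation shows that if $n_k\ge3$, then $n_k\le n_{k'}+n_{k''}$ for some positive $k',k''$ with sum $k$.

Suppose $f\ne0$. Then $n_k/k$ has a maximum $1/\sigma$, attained at some $k$ with $n_k\le2$. By homogeneity, the coefficient of $Q^{(j+1)\sigma}p^j/j!$ in $f$ is $c_jy^{(j+1)m-2j}$, where
$$m=\frac{\sigma\kappa-2+2\nu}{2\nu-1}<0 .$$
We put $c_j=0$ if $(j+1)\sigma$ is not an integer. By construction $(c_0,c_1)\neq(0,0)$.

Take the coefficient of $Q^{2\sigma}$ in the first equation of (8), and of $Q^{3\sigma}$ in the other two. By maximality, only the terms just described contribute. We obtain
$$c_1=-\tfrac14\sigma^2mc_0^2,\qquad c_2=-2\sigma^2(m-1)c_0c_1,\qquad (3m-4)c_2=-2\sigma^2m(m-1)c_0c_1 .$$
So $c_0,c_1,c_2$ are all nonzero, and $3m-4=m$. This contradicts $m<0$.

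**The case $n\ge1$.** By induction, $f-f^{(0)}$ is divisible by $\prod x_i^2$. Suppose it is nonzero. Let $k\geq1$ be minimal with $f^{(k)}\neq0$, and let $P$ be the lowest form in $x$ of $f^{(k)}$, of degree $l$. We use
$$f_{psi}=\langle f_{ss},f_{iy}\rangle-\langle f_{si},f_{sy}\rangle,\qquad \delta_{ij}f_{pss}=\langle f_{si},f_{sj}\rangle-\langle f_{ss},f_{ij}\rangle.\tag{9}$$

Suppose $f^{(0)}\ne0$. Its lowest form $R$ has degree $r\ge4$, by (2). Take the coefficient of $Q^k$ in (9). The first equation shows that $f^{(k)}_p$ has order at least $l+r-2$. The second, in degree $l+r-4$, gives $\sum_mP_mR_{mij}=0$. Contracting with $x_j$ contradicts Lemma 4.2.

Suppose $f^{(0)}=0$. Take the coefficient of $Q^{2k}$ in (9). The first equation shows that $f^{(2k)}_p$ has order at least $2l-2$. The second, in degree $2l-4$, gives $\sum_m(P_{im}P_{jm}-P_mP_{mij})=0$. Contracting with $x_j$ gives $\operatorname{Hess}(P)\operatorname{grad}P=0$, again a contradiction. ∎

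## 5. From the smoothing to the nodal threefold

Let $X$ be a nodal Mori fibre space over a point or over $\mathbb P^1$. In the second case let $F$ be the class of a fibre. In the first case omit $F$ and $Q$ below.

Let $\tilde X$ be the blow-up of the nodes, with exceptional quadrics $E_i$. Since $X$ is $\mathbb Q$-factorial, the two rulings of $E_i$ have the same class $\ell_i$. We have $E_i\ell_i=-1$, $E_i^3=2$ and $K_{\tilde X}=K_X+\sum E_i$. Since $\tilde X$ is rationally connected, there is an orthogonal decomposition
$$H^{\rm ev}(\tilde X)=A\oplus\bigoplus_i(\mathbb CE_i\oplus\mathbb C\ell_i),$$
where $A$ is the subring generated by $K_X$ and $F$. For a curve class $\beta$, put $k_i=E_i\beta$.

The next lemma uses the degeneration formula [Li] and a dimension count of the kind in [LR].

**Lemma 5.1.** *Let $\beta$ have nonzero image in $X$. Consider genus zero invariants of class $\beta$ whose insertions are homogeneous classes of $A$, or classes $E_j$, $\ell_j$.*

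1. *If such an invariant is nonzero and has $r_i$ insertions $\ell_i$, then $k_i+r_i\ge0$. The inequality is strict if $E_i$ or $\ell_i$ is inserted.*
2. *If all $k_i=0$ and all insertions lie in $A$, the invariant equals the relative invariant of $(\tilde X,\sum E_i)$ with no contact points.*
3. *If $X$ is Fano and has a smoothing with smooth total space, the invariants in 2 equal those of the smoothing.*

*Proof.* We may assume that all insertions have positive degree. Degenerate $\tilde X$ to the normal cone of $E_i$. The insertions $E_i$ and $\ell_i$ lift to classes that vanish on the main component. The other insertions lift to classes that vanish on the new component.

Consider a nonzero term of the degeneration formula. On the main component, let it have class $\beta_1$, contact orders $m_j\ge1$, and relative insertions of codimensions $c_j\geq0$. Write $\beta=\beta_1+b\ell_i$, so that $k_i=\sum m_j-b$. Let $\Sigma$ be the sum of $\operatorname{codim}-1$ over the other insertions. The absolute and relative dimension constraints are
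$$-K_{\tilde X}\beta_1+b=\Sigma+r_i,\qquad -K_{\tilde X}\beta_1-\sum(m_j-1)=\Sigma+\sum c_j .$$
Therefore
$$k_i+r_i=\sum_j(2m_j-1+c_j).$$
The right side is at least the number of contact points. If $E_i$ or $\ell_i$ is inserted, connectedness forces a contact point. This proves 1. Degenerating along all the $E_i$ at once proves 2.

For 3, make a base change of order two and blow up the nodes. The central fibre becomes $\tilde X$ with a quadric threefold attached along each $E_i$. The absolute constraint is now $-K_X\beta_1=\Sigma$, which gives $\sum(2m_j-1+c_j)=0$. So again there are no contact points. ∎

The *ambient module* is $A[[z]]$ with $\theta=z\partial_z-U/z+\mu$, where $U$ is small quantum multiplication by $-K_X$, computed using only classes with $F\beta=0$ and all $k_i=0$.

**Theorem 5.2.** *Suppose the ambient module has a block of type $\mathrm{II}_\alpha$ with $\alpha\ge0$, of type $\mathrm{III}_\gamma$, or of type $\mathrm{IV}_{\nu,\kappa}$ with $\kappa\le0$. Here types II and III refer to the Fano case, and type IV to the fibred case. Then $X$ is obstructed. If $X$ is smooth, type $\mathrm{II}_{-1/6}$ also suffices.*

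*Proof.* **Step 1: a lattice.** Restrict the big quantum parameter to $\tau\in A$, and weight a class $\beta$ by $Q^{F\beta}\prod x_i^{2k_i}$. This suppresses the Novikov variable that records $-K_{\tilde X}\beta$. By the dimension axiom, restoring it only rescales $z$, $\tau$ and the basis, so the blocks are unaffected.

Put $\mathcal O=\mathbb C[[Q,x,\tau]]$, with maximal ideal $\mathfrak m$. Let $L$ be the $\mathcal O[[z]]$-span of $A$ and of the vectors
$$\varepsilon_i=x_i^{-1}E_i,\qquad \varepsilon_i'=x_i\ell_i .$$
The pairing on $L$ is perfect. The involution $x_i\mapsto-x_i$ preserves the connection, and changes the signs of $\varepsilon_i$ and $\varepsilon_i'$.

Consider a matrix entry of multiplication by a class of $A$ or by some $E_j$. In the latter case, remove $E_j$ by the divisor axiom. Suppose that $r$ of the two arguments equal $\varepsilon_i'$ and $r'$ equal $\varepsilon_i$. A class with nonzero image in $X$ then contributes with $x_i$-exponent $2(k_i+r)-(r+r')$. This is nonnegative by Lemma 5.1(1).

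Contracted classes contribute only through
$$\langle\ell_i\rangle_{\ell_i}=-2,\qquad \langle\ell_i,\ell_i\rangle_{2\ell_i}=-1 .$$
The first holds because each ruling sweeps out $E_i$. For the second, consider the pencil $\pi$ of conics through two general points of $E_i$, with the two sections $s_1,s_2$. The normal bundle of $E_i$ pulls back to $\pi^*\mathcal O(-1)\otimes\mathcal O(-s_1-s_2)$. Its $R^1\pi_*$ is the obstruction bundle, and has degree $-1$.

Combining these numbers with $E_i^3=2$, we find that multiplication by $A$ is regular, and that
$$E_i\star=4x_i^{-2}\,\Pi_i+(\text{regular}).$$
Here $\Pi_i$ is the orthogonal projection onto $\varepsilon_i-\varepsilon_i'$.

**Step 2: removing the poles.** Let $L^0$ be the span of $A$ and the vectors $e_i=\varepsilon_i+\varepsilon_i'$. Let $L^\infty$ be the span of the $\varepsilon_i-\varepsilon_i'$. Then $z\theta=z^2\partial_z+\Lambda+M$, where $\Lambda=\sum4x_i^{-2}\Pi_i$ and $M$ is regular. The graph of $T:L^0\to L^\infty$ is $z\theta$-stable exactly when
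$$T=\Lambda^{-1}\big(TM_{00}+TM_{0\infty}T-M_{\infty0}-M_{\infty\infty}T-z^2\partial_zT\big).$$
This equation has a unique solution, by $\mathfrak m$-adic iteration. Its $i$th row is divisible by $x_i^2$.

Let $L'$ be the graph. It is a direct summand of $L$, is stable under the involutions, and has a perfect pairing.

Let $v$ be one of $\partial_\tau$, $Q\partial_Q$, $x_i\partial_{x_i}$. By the divisibility of $T$, the operator $z\nabla_v$ maps $L'$ into $L$. If the induced linear map $L'\to L/L'$ were nonzero, its lowest coefficient in $z$ would intertwine the two operators $U$. But $U$ is regular on $L'$, while its inverse on $L/L'$ has entries in $\mathfrak m$. So every intertwiner is zero, and $z\nabla_v$ preserves $L'$.

**Step 3: no residue along $x_i=0$.** The residue of $\nabla_{x_i\partial_{x_i}}=x_i\partial_{x_i}+2z^{-1}E_i\star$ preserves the even and odd parts of $L'/x_iL'$.

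It vanishes on the even part. Indeed, the entries of $E_i\star$ between even basis vectors are sums of terms with a factor $k_ix_i^{2k_i}$, where $k_i\ge0$.

The odd part has rank one. There the residue is independent of $z$, because it commutes with $\theta$. It is then zero, because the pairing is flat.

So $L'$ is a quantum module over $\mathcal O$, logarithmic only along $Q=0$.

By parity, the closed fibre of $L'$ is the direct sum of the ambient module and the lines $\mathbb Ce_i$. On each line, flatness forces $\mu=0$ and $F=0$, and rescaling $e_i$ gives a normal basis.

Modulo $z$, the orthogonal projection $\mathrm{pr}$ onto $L'$ commutes with the operators $C_v$. Hence
$$C_{\partial_{x_i}}\mathrm{pr}(1)=\mathrm{pr}(2\varepsilon_i)\equiv e_i \pmod{\mathfrak m}.$$
The directions $\tau$ give all of $A$, so $v\mapsto C_v\,\mathrm{pr}(1)$ is surjective.

The block of $L'$ containing the given ambient block therefore satisfies the hypotheses of §4. By Proposition 4.1, over an algebraic closure $K$ of $\operatorname{Frac}\mathcal O$ it contains a block $B$ of rank at least 3 or of type $R_\alpha$. The other summands have different eigenvalues, so $B$ is a block of $L\otimes K$.

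**Step 4: the remaining parameters.** Adjoin one of the remaining coordinates $\zeta$ on $H^{\rm ev}(\tilde X)$. By Lemma 5.1(1) and the dimension axiom, the structure constants lie in $K[[\zeta]]$. The block $B$ extends over this ring.

The operators $C_v$ in the old directions span a commutative algebra with a cyclic vector on $B/zB$. This algebra contains $C_{\partial_\zeta}$, which commutes with it. So there is a derivation $\partial=\partial_\zeta-\sum c_jv_j$, with $v_j$ old directions, such that $C_\partial=0$ on $B/zB$.

Then $\nabla_\partial$ preserves $B$ and commutes with $\theta$. Solving $\nabla_\partial=0$ order by order in $\zeta$ shows that $B$ is the base change of $B|_{\zeta=0}$ along $K\cong\ker\partial\subset K[[\zeta]]$. So it remains a single block of the same kind. Repeating this for each remaining coordinate proves the theorem. ∎

## 6. Proof of Theorem B

Prokhorov proved that every $X$ outside the stated list is rational [P2, Theorem 1.1]. A smooth Fano threefold of genus 8 is birational to a smooth cubic [IP]. We show that the other members of the list are obstructed.

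A nodal Fano threefold has a smoothing with smooth total space [Fr, Na], with the same Picard rank, index and degree [JR]. By Lemma 5.1(3), the ambient module is the small quantum module of the smoothing.

This module is generated by $1$. Put $D=-\theta-\frac32$. After a scalar shift of $U$, its relation is the following known quantum differential operator [Go, CCGK], where $c\neq0$.

- For index 1 and genus $2,3,4,5$, with $\gamma=\frac13,\frac14,\frac16,0$ respectively:
$$D^4-cz^{-1}(D+\tfrac12-\gamma)(D+\tfrac12)(D+\tfrac12+\gamma).$$
- For index 2 and degree $1,2,3$, with $\alpha=\frac16,0,-\frac16$ respectively:
$$D^4-cz^{-2}(D+\tfrac12-\alpha)(D+\tfrac32+\alpha).$$
- For index 1 and genus 6:
$$D^4-2z^{-1}(2D+1)(11D^2+11D+3)-4z^{-2}(2D+1)(2D+3).$$

The eigenvalue $0$ of $U$ has multiplicity 3 in the first case and 2 in the others. Factor the operator according to the slopes of its Newton polygon. This shows that the block at $0$ is Fuchsian, with indicial polynomial given by the coefficient of the most negative power of $z$.

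By Lemma 3.1, the three cases give types $\mathrm{III}_\gamma$, $\mathrm{II}_\alpha$ and $\mathrm{II}_0$. Theorem 5.2 completes the proof. ∎

## 7. Proof of Theorem A

The fibres of $X\to\mathbb P^1$ are irreducible because $\rho(X)=2$. They are reduced because $X$ is factorial and has a section. The relative anticanonical algebra therefore embeds $X$ as a hypersurface in a weighted projective bundle [Co].

For $d=3,2,1$, the equation has degree $h=3,4,6$ respectively, and has the form
$$\varphi_3(u)=0,\qquad w^2=\varphi_4(u),\qquad w^2=v^3+\varphi_4(u)v+\varphi_6(u).$$
Here $u=(u_1,\dots,u_{d+1})$ are the variables of weight one.

Put $\xi=[X]/h$, and write the class of $\{u_i=0\}$ as $\xi-\delta_iF$. The $\delta_i$ lie in $\frac1d\mathbb Z$ and are congruent modulo $\mathbb Z$. The coefficient of $\prod u_i^{m_i}$ is a binary form of degree $\sum m_i\delta_i$ in the coordinates $t_0,t_1$ of $\mathbb P^1$. With $\delta=\sum\delta_i$, we have
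$$-K_X=\xi+(2-\delta)F,\qquad \xi^2F=d,\qquad \xi^3=d\delta,\qquad (-K_X)^3=2d(3-\delta).$$

### 7.1. The case $\delta\ge2$

Here $X$ is obstructed, by Theorem 5.2 and the following computation.

**Proposition 7.1.** *The ambient module has a block of type $\mathrm{IV}_{\nu,\kappa}$, with $\nu=1-1/h$ and $\kappa=2-\delta$.*

*Proof.* First let $X$ be any smooth hypersurface of the above form with all $\delta_i\ge0$, of any Picard rank. Its class is globally generated, and it avoids the orbifold locus of the bundle. Let $q$ record the degree of vertical curves, those with $F\beta=0$.

By the mirror theorem [CCIT], the vertical part of the small $J$-function is $e^{-\lambda q/z}I$, where $\lambda$ is a constant and
$$I=q^{\xi/z}\sum_{k\ge0}q^k\,\frac{\prod_{j=1}^{hk}(h\xi+jz)}{\prod_i\prod_{j=1}^{a_ik}(a_i\xi-\delta_iF+jz)} .$$
The $a_i$ are the weights of the four fibre variables, and $\delta_i=0$ for $v$ and $w$. Put $\Xi=zq\partial_q$. Comparing consecutive terms and using $F^2=0$ gives
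$$\Xi^2(\Xi-\delta F)I=cq\,\big(\Xi+z/h\big)\big(\Xi+z-z/h\big)I,\qquad c\ne0.\tag{10}$$

At $q=1$, the operator $N=\xi\star+\lambda$ therefore satisfies $N^2(N-\delta F-c)=0$. Also $U+\lambda=N+(2-\delta)F$. So the block at $-\lambda$ is free of rank two over $\mathbb C[[z]][F]/(F^2)$, and $N^2=0$ on it. Modulo $F$, equation (10) gives the exponents $-\nu-\frac12$ and $\nu-\frac32$, as in §6. Lemma 3.1(3) proves the proposition in this case.

The function $I$ depends on the $\delta_i$ only through $\delta F$. Hence the vertical invariants have the form
$$\langle\xi^i,\xi^j\rangle_k=\delta\,a_{ijk},\qquad\langle\xi^iF,\xi^j\rangle_k=b_{ijk},\qquad\langle\xi^iF,\xi^jF\rangle_k=0,\tag{11}$$
with constants depending only on $d$. It remains to prove (11) for the ambient module of an arbitrary nodal $X$. We do not assume that $X$ is smoothable. Instead we smooth it after attaching tails.

Blow up $m\gg0$ general points $(b_j,0)$ of $\mathbb P^1\times\mathbb A^1$. Let $\pi_0$ be an equation of the proper transform $B_0$ of $\mathbb P^1\times\{0\}$. Let $\pi_1$ be an equation of the proper transform of $\bigcup_j\{b_j\}\times\mathbb A^1$. It is a section of the globally generated bundle $\mathcal L=\mathcal O(B_0)\otimes\mathcal O_{\mathbb P^1}(m)$, and does not vanish on $B_0$.

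In the equation of $X$, replace $u$ by $\pi_1u$, twisting the bundle accordingly. Then add $\pi_0^2G(u)$, where $G$ is a general form of degree $h$. The coefficients of $G$ lie in the bundles $\mathcal L^{h-2}\otimes\mathcal O_{\mathbb P^1}(2m+\sum m_i\delta_i)$, which are globally generated.

By Bertini's theorem, the only singularities of the total space are fourfold nodes at the nodes of $X$. Blowing them up gives a projective semistable degeneration near $0\in\mathbb A^1$. Its general fibre is smooth, with twists $\delta_i+m\geq0$. Its central fibre consists of $\tilde X$, a quadric attached along each $E_i$, and $m$ smooth fibrations with all twists equal to 1, attached along smooth fibres $S$.

Apply the degeneration formula to vertical classes, representing $F$ by a general fibre over $B_0$. Vertical curves have no contact with the surfaces $S$. They have no contact with the $E_i$, by the count in Lemma 5.1(3).

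Imposing the relative condition along $S$ does not change these invariants. Indeed, the correction is a relative invariant of $(S\times\mathbb P^1,S)$ with insertions pulled back from $S$. Twice this invariant is the corresponding absolute invariant of $S\times\mathbb P^1$, which is zero.

So each invariant of the general fibre is the ambient invariant of $X$ plus those of the tails. The general fibre has total twist $\delta+m(d+1)$, and each tail has total twist $d+1$. Subtracting gives (11) for $X$. ∎

### 7.2. The case $\delta<2$

Order the twists so that $\delta_1\ge\dots\ge\delta_{d+1}$. The generic fibre is smooth, and its Picard group is generated by $-K$. This has three consequences.

- The divisor $\{u_1=0\}$ is integral.
- We have $\delta_1+(h-1)\delta_{d+1}\ge0$. Otherwise the generic fibre is singular at the point where only $u_{d+1}$ is nonzero.
- We have $\delta_d\ge0$. Otherwise the generic fibre contains a line if $d=3$, and is singular if $d\le2$.

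If all twists are zero, $X$ is a product and $\rho(X)>2$. If they are $(2,0,0,-1)$, then $\{u_1=0\}$ is given by a constant binary cubic and is not integral. The remaining solutions with $\delta<2$ are the following.

| Case | $d$ | Twists | Birational model |
|---|---|---|---|
| (a) | 3 | $(\frac13,\frac13,\frac13,\frac13)$ | $\mathbb P^3$ |
| (b) | 1, 2, 3 | $(1,0,\dots,0)$ | del Pezzo threefold of degree $d$ |
| (c) | 2 | $(\frac12,\frac12,\frac12)$ | conic bundle, discriminant of degree 8 |
| (d) | 3 | $(\frac23,\frac23,\frac23,-\frac13)$ | conic bundle, discriminant of degree 7 |
| (e) | 3 | $(\frac43,\frac13,\frac13,-\frac23)$ | quartic double solid |
| (f) | 2 | $(\frac32,\frac12,-\frac12)$ | double Veronese cone |

For general members these links are known [BCZ, Gr]. We must control the singularities for every member.

**Case (a).** Here $X$ is a divisor of bidegree $(1,3)$. It projects birationally to $\mathbb P^3$.

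In the remaining cases put $T_j=t_ju_1$.

**Case (b).** This substitution exhibits $X$ as the blow-up of a del Pezzo threefold $V$ of degree $d$ along the curve $T_0=T_1=0$. A singular point of $V$ on this curve would give a curve of singular points on $X$. So $V$ is smooth along the curve and nodal elsewhere. It has $\operatorname{rk}\operatorname{Cl}V=1$. By §6, $V$ is obstructed unless it is a singular cubic, in which case it is rational.

**The flop in cases (d), (e), (f).** The coefficient of $u_1u_{d+1}^{h-1}$ is a nonzero constant, after a linear change of $u_1,u_2,u_3$ in case (d). So $X$ is smooth along the section $u_1=\dots=u_d=0$.

The first move of the two-ray game replaces this section by the curve $t_0=t_1=0$. The resulting threefold $X^+$ has the same equation, with unstable locus
$$\{t_0=t_1=u_{d+1}=0\}\cup\{u_1=\dots=u_d=0\}.$$
The same monomial shows that $X^+$ is smooth along the new curve. Hence $X^+$ is nodal and $\mathbb Q$-factorial, of Picard rank two.

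**Cases (c) and (d).** The map $(u_1:u_2:u_3)$ makes $X$, respectively $X^+$, a conic bundle over $\mathbb P^2$. Its discriminant $\Delta$ has degree 8, respectively 7. Since the relative Picard rank is one, the map is flat and preimages of irreducible curves are irreducible. The curve $\Delta$ is reduced because the singularities are isolated.

We claim that $\Delta$ has multiplicity at most 2 everywhere. At the vertex of a conic of rank two, the threefold has local equation $xy=\Delta$, and the claim follows from nodality.

Near a conic of rank one, write the equation as $w^2=ax^2+2bxy+cy^2$, with $a,b,c$ in the maximal ideal $\mathfrak n$ of the base. Suppose $b^2-ac\in\mathfrak n^3$. After a linear change of $x,y$, we then have $b,c\in\mathfrak n^2$. The point $x=w=0$ is singular with tangent cone of rank at most 3, so it is not a node. This proves the claim.

Take a standard model over a blow-up $S\to\mathbb P^2$ (see [P1]). Its discriminant $\Delta_S$ contains the proper transform of $\Delta$. By the multiplicity bound, $2K_S+\Delta_S$ is at least the pullback of $2K_{\mathbb P^2}+\Delta$, so it is effective. Theorem 2.2 shows that $X$ is obstructed.

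**Case (e).** Multiply the equation by $u_1$ and put $W=u_1u_4$. We obtain a quartic double solid $V\subset\mathbb P(1,1,1,1,2)$, and $X^+$ is its blow-up along the line $T_0=T_1=W=0$. The exceptional divisor $\{u_1=0\}$ has equation
$$u_4\,g(u_2,u_3)+t_0\,g_0(u_2,u_3)+t_1\,g_1(u_2,u_3)=0 .$$
A singular point of $V$ on the line is a common root of $g,g_0,g_1$. There is none, because this divisor is integral. So $V$ is nodal with $\operatorname{rk}\operatorname{Cl}V=1$, and it is obstructed by §6.

**Case (f).** Multiply the equation by $u_1^2$, and put $Y=u_1u_3$ and $W=u_1w$. We obtain a double Veronese cone $V\subset\mathbb P(1,1,1,2,3)$ with $\operatorname{rk}\operatorname{Cl}V=1$. The threefold $X^+$ is its blow-up at the double point $o=\{T_0=T_1=Y=W=0\}$.

The exceptional quadric is integral, so $o$ is an $A_k$ point. Since $X^+$ is nodal, $k\le3$, and all other singular points of $V$ are nodes. If $k=1$, then §6 applies. For $k=2,3$ we deform the link.

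We use Rams's defect formula [Ra, Theorem 4.1]. Resolve $V$ by successively blowing up singular points. The formula says that $h^{1,1}$ of the resolution is one, plus the number of points blown up, plus the dimension of the cokernel of
$$\{\text{forms of degree }4\}\longrightarrow\mathbb C[x]/(x^{\lceil k/2\rceil})\oplus\bigoplus_{\text{nodes}}\mathbb C .$$
Here $o$ is written locally as $x^{k+1}+x_2^2+x_3^2+x_4^2=0$. Since $\operatorname{rk}\operatorname{Cl}V=1$, this map is surjective.

For $k=2,3$ we have $\lceil k/2\rceil=k-1$. There is a form of degree 2 that vanishes at no singular point. One of the forms $u_2T_0$, $u_2T_1$, $Y$ has order exactly one in $\mathbb C[x]/(x^k)$. Multiplying by these two forms shows that sextics surject onto $\mathbb C[x]/(x^k)\oplus\bigoplus\mathbb C$. This is the tangent space to the product of the versal deformations of the singularities.

So $V$ has a deformation, with parameter $r$, that preserves the nodes and replaces $x^{k+1}$ by $x^2(x-r)^{k-1}$. Blowing up the singular sections one after another gives a smooth projective family. Its second Betti number is constant, so the nearby nodal threefolds $V_r$ are $\mathbb Q$-factorial. They are obstructed by §6. By Proposition 2.1, so is $X$.

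Thus $X$ is obstructed except in the two rational cases listed in Theorem A. ∎

## 8. Proof of Theorem C

We first check that *every irrational, rationally connected nodal Mori fibre space is obstructed*.

For Fano threefolds and for del Pezzo fibrations of degree at most 3, this was shown in §§6–7. Fibrations of degree at least 5 over $\mathbb P^1$ are rational. Those of degree 4 are birational to conic bundles. A conic bundle over a rational surface has a standard model. If $|2K_S+\Delta|\neq\emptyset$, it is obstructed by Theorem 2.2. Otherwise it is rational or birational to a smooth cubic threefold [P1, §1], which is obstructed by §6.

Now consider the family in Theorem C. Rational connectedness is deformation invariant, so we may assume that all fibres are rationally connected. If the very general fibre is irrational, it is obstructed. Then every fibre is obstructed, hence irrational, by Proposition 2.1. If the very general fibre is rational, every fibre is rational by the specialisation theorem of Kontsevich and Tschinkel [KT]. ∎
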